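\documentclass{article}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SP}{\mathcal{S}_{\mathrm{Pfaff}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\ecl}{\operatorname{ecl}}
\DeclareMathOperator*{\opt}{opt}
\let\sub=\subseteq
\let\e=\varepsilon

\newenvironment{proof}[1][Proof]
{\medskip\noindent{\bf #1:\/} }{\hfill $\Box$ \medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{A theorem of the complement for closed sets\\ in the Pfaffian structure}
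\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every open set definable from unrestricted Pfaffian functions
is defined by an existential formula in the same functions and the
exponential. The Pfaffian structure is therefore the Boolean algebra generated
by the sub-Pfaffian sets, and no limit operation is needed to describe it. We
give an algorithm that turns any formula into a Boolean combination of
existential formulas, in singly exponential time when the number of quantifier
blocks is fixed. It follows that the first-order theory is decidable relative
to the existential theory, and that the same oracle suffices to compute the
homology of Hausdorff limits, relative closures and all other definable sets.
An example shows that, for a given Pfaffian chain, Boolean combinations cannot
be avoided.
\end{abstract}

\section*{Introduction}

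Let $f=(f_1,\ldots,f_\ell)$ be a {\em Pfaffian chain} on $\R^m$, that is, a
sequence of analytic functions satisfying
\begin{equation}\label{eq:chain}
\partial f_i/\partial x_j=P_{ij}(x,f_1(x),\ldots,f_i(x))
\end{equation}
for some real polynomials $P_{ij}$. A {\em term} is an expression built from
variables, rational numbers and the coefficients of the $P_{ij}$ by means of
$+,-,\cdot,\exp$ and $f_1,\ldots,f_\ell$. {\em Formulas} are built from
equations and inequalities between terms by Boolean operations and by
quantifiers ranging over all of $\R$. A set is {\em definable} over $f$ if it
is given by a formula, and {\em sub-Pfaffian} over $f$ if it is given by an
existential formula. Chains can be concatenated, and real parameters can be
appended to them as constant functions. As $f$ varies, the definable sets
therefore make up the structure $\SP$ generated by all total Pfaffian
functions.

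Khovanskii~\cite{kh} proved that sub-Pfaffian sets have finitely many
connected components. In the early 1980s, van den Dries conjectured that the
Pfaffian functions generate a model complete structure (see~\cite{ls}): the
complement of a sub-Pfaffian set should be sub-Pfaffian, possibly over a
longer chain. This is known for the exponential alone~\cite{w96}. It is also
known for functions restricted to compact boxes~\cite{w96,g96}, where
Gabrielov and Vorobjov~\cite{gv01} gave an algorithm that uses an oracle for
the consistency of Pfaffian systems; see~\cite{bv,mv} for later work in the
restricted setting.

In the unrestricted case, the known descriptions of the definable sets require
additional operations or additional sets. Wilkie~\cite{w99} proved that $\SP$
is o-minimal by taking iterated topological closures, a construction made
effective in~\cite{bs}. Gabrielov~\cite{g03} used relative closures of
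one-parameter families. The simplest of those are Hausdorff limits, whose
Betti numbers were bounded by Zell~\cite{z}. Lion and Speissegger~\cite{ls}
obtained model completeness of the Pfaffian closure in the language of all
nested Rolle leaves.

\subsection*{Main results}

We show that the original functions are enough.

\begin{theorem}\label{th:main}
Every open set definable over $f$ is sub-Pfaffian over $f$. In particular, the
complement of a closed sub-Pfaffian set is sub-Pfaffian, and every definable
set is a finite union of differences of open sub-Pfaffian sets.
\end{theorem}

Thus every formula is equivalent to a Boolean combination of existential
formulas, a property called {\em near model completeness}. Such a combination
can be found without any oracle. We consider prenex formulas with $\nu\geq1$
blocks of like quantifiers and size $L\geq 2$, the size being the number of
symbols (see section~\ref{sec:strategy}). Constants in $O(\cdot)$ depend only
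on $f$.

\begin{theorem}\label{th:eff}
There is an algorithm which, given a formula $\Phi(x)$ of size $L$ with $\nu$
blocks, constructs in time $2^{L^{O(\nu^2)}}$ an integer $M$ and existential
formulas $\Theta_N(x)$ and $\Psi_N(x)$ such that, for all real $x$,
\begin{equation}\label{eq:normal}
\Phi(x)\iff\bigvee_{N=1}^{M}\bigl(\Theta_N(x)\wedge\neg\Psi_{N+1}(x)\bigr).
\end{equation}
\end{theorem}

For a given chain, one cannot go from there to model
completeness.\footnote{As we recall it, van Hille, Jones, Kirby and
Speissegger showed that model completeness can fail for a chain without the
exponential; we could not check the reference. Our terms always include
$\exp$.}

\begin{theorem}\label{th:sharp}
There is a Pfaffian chain $f$ on $\R^2$, and a family of compact plane curves
given by a quantifier-free formula over $f$, whose Hausdorff limit is not
sub-Pfaffian over $f$, even if real parameters are allowed.
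\end{theorem}

The limit in this example is sub-Pfaffian over another chain. So we do not
settle the conjecture of van den Dries itself: after Theorem~\ref{th:main}, it
remains open for nowhere dense sets.

\subsection*{Applications}

Hausdorff limits of fibers of a definable family are definable with
parameters~\cite{ms}. By Theorem~\ref{th:main}, their complements are
sub-Pfaffian. Likewise, a relative closure
$(X,Y)_0=\{x\mid (x,0)\in\overline X\setminus\overline Y\}$ is the difference
of two open sub-Pfaffian sets.

Theorem~\ref{th:eff} extends the algorithmic theory of~\cite{gv01} to
unrestricted functions. By {\em the oracle} we mean an oracle that decides
existential sentences.

\begin{corollary}\label{cor:dec}
A sentence of size $L$ with $\nu$ blocks can be decided in time
$2^{L^{O(\nu^2)}}$ with $L^{O(\nu^2)}$ calls to the oracle. With the oracle,
one can also compute from any formula the homology groups of the set that it
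defines.
\end{corollary}

We claim no time bound for the second assertion. The proofs also give a growth
estimate. Let $e_r$ denote the $r$-th iterate of $\exp$.

\begin{corollary}\label{cor:growth}
Let the graph of $h:\R^n\times\R\to\R$ be given by a formula of size $L$ with
$\nu$ blocks. There is an integer $r\leq L^{O(\nu^2)}$ such that, for each
$p\in\R^n$, we have $|h(p,t)|<e_r(t)$ for all large $t$.
\end{corollary}

The existence of some $r$ follows from the work of Lion, Miller and
Speissegger~\cite{lms}. For explicit estimates in the quantifier-free case,
see~\cite{g03,vo}.

\begin{rem}
The results also cover chains on an open cube, ball or orthant. Indeed, such a
domain is the image of $\R^m$ under a Pfaffian diffeomorphism built from
square roots or exponentials, and the chain can be pulled back.
\end{rem}

\subsection*{Organization of the paper}

Section~\ref{sec:strategy} introduces min-max functions and explains the
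strategy. In section~\ref{sec:crit}, we enclose the graph of such a function
in a sub-Pfaffian set with finite fibers. Section~\ref{sec:scales} shows that
a sub-Pfaffian set with empty interior has no point with widely separated
coordinates. These two facts are combined in section~\ref{sec:approx}, which
contains the proofs of Corollary~\ref{cor:growth} and Theorem~\ref{th:main}.
Theorem~\ref{th:eff} and Corollary~\ref{cor:dec} are proved in
section~\ref{sec:eff}, and Theorem~\ref{th:sharp} in section~\ref{sec:ex}.

\section{Reduction to min-max functions and strategy}\label{sec:strategy}

We use the o-minimality of $\SP$~\cite{w99} and its standard
consequences~\cite{vdd}: dimension theory, generic smoothness, definable
choice and triangulation. Auxiliary curves may be defined with real
parameters.

In the {\em size} of a term or a formula, each variable counts as one symbol,
rational numbers are written in binary, and a subterm used several times is
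written only once. By~\eqref{eq:chain} and the chain rule, each partial
derivative of a term of size $S$ is then a term of size $O(S)$.

\begin{lemma}\label{lem:flat}
Let $Z$ be defined by an existential formula of size $S$ with real parameters.
Then $Z$ is a coordinate projection of $\{z\in\R^n\mid h(z)=0\}$, where
$n=O(S)$ and $h$ is a polynomial in $z$ and in a Pfaffian chain of length
$O(S)$. This chain consists of functions $\exp(z_i)$ and
$f_j(z_{i_1},\ldots,z_{i_m})$. The set $Z$ has at most $2^{O(S^2)}$ connected
components.
\end{lemma}

\begin{proof}
Remove the negations, and replace each inequality $g>0$ by $gz^2-1=0$ with a
new variable $z$. Sums of squares and products then reduce the formula to one
equation. Name every subterm by a new variable, and let $h$ be the sum of the
squares of the resulting equations. It has degree at most $4$.

By Khovanskii's theorem, the zero set in $\R^n$ of a polynomial of degree
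$\beta$ in a chain of length $l$, whose defining polynomials have degree at
most $\alpha$, has at most $2^{l(l-1)/2}\,O(n(\alpha+\beta))^{n+l}$ components
(see~\cite{kh}, \cite[Corollary~3.3]{gv04} or~\cite{ln}). This gives the last
assertion.
\end{proof}

Throughout, $I=[-1,1]$.

\begin{definition}
A {\em min-max function} of {\em depth} $k$ is a function
\begin{equation*}
V(p)=\opt_{y_1\in I^{m_1}}\cdots\opt_{y_k\in I^{m_k}}\ g(p,y_1,\ldots,y_k),
\end{equation*}
where $g$ is a term and each $\opt$ is either $\min$ or $\max$. Its {\em size}
is the size of $g$. Its {\em width} is the total number of variables, free and
bound, which we may assume to be at least $2$.
\end{definition}

Min-max functions are definable and locally Lipschitz. Theorems~\ref{th:main}
and~\ref{th:eff} both rest on the following statement.

\begin{proposition}\label{prop:limit}
Let $\Phi(x)$ be a formula of size $L$ with $\nu$ blocks. One can construct,
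in time $L^{O(\nu^2)}$, a min-max function $V(x,t)$ of depth $2\nu$, width
$O(L)$ and size $L^{O(\nu^2)}$, whose term takes values in $[0,1]$, such that
for every $x$,
\begin{equation*}
\lim_{t\to+\infty}V(x,t)=
\begin{cases}1&\text{if $\Phi(x)$ holds,}\\ 0&\text{otherwise.}\end{cases}
\end{equation*}
\end{proposition}

Each block of quantifiers is first replaced by a double limit, and the two
limits are merged by making one parameter a tower of exponentials in the
other. To remove the last limit, we observe that for most levels $c$ the
solutions of $V(x,t)=c$ lie in a finite sub-Pfaffian set. Its cardinality is
described by a Boolean combination of existential formulas. Once the
cardinality is known, an existential formula can list the set, and so reach a
value of $t$ after which $V$ no longer crosses the level $c$.

\section{Construction of the critical sets}\label{sec:crit}

\begin{proposition}\label{prop:crit}
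Let $V:\R^n\to\R$ be a min-max function of size $S$, depth $k$ and width $w$.
One can construct an existential formula of size $S\,w^{O(k+1)}$ defining a
set $\Gamma(V)\sub\R^n\times\R$ which contains the graph of $V$ and has finite
fibers over $\R^n$.
\end{proposition}

The set $\Gamma(V)$ is given by first-order optimality conditions. Property
(b) in the proof is the chain rule that defines the conservative fields of
Bolte and Pauwels~\cite{bp}; see~\cite{pa} for its use in min-max problems.

We need two facts on the generalized gradient $\partial F$ of a locally
Lipschitz function~\cite[Sections~2.3--2.5]{cl}. First, $\partial F(p)$ is the
convex hull of the limits of gradients $\nabla F(p_i)$, where $p_i\to p$
avoids any prescribed null set. Second, if $\phi$ is $C^1$ and $F-\phi$ has a
local extremum at $q$ on a closed convex set, then for some
$\zeta\in\partial F(q)$, one of the vectors $\pm(\zeta-\nabla\phi(q))$ lies in
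the normal cone of that set at $q$.

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
We define $\Lambda(V)\sub\R^n\times\R\times\R^n$ by induction on the depth. If
$V$ is a term, let $\Lambda(V)=\{(p,V(p),\nabla V(p))\mid p\in\R^n\}$. If
$V(p)=\opt_{y\in I^s}U(p,y)$, let $\Lambda(V)$ be the set of $(p,v,\xi)$ for
which there exist $\lambda_a\geq0$, $y^a\in I^s$, $\xi^a\in\R^n$ and
$\eta^a\in\R^s$, for $0\leq a\leq n$, such that
\begin{gather*}
\bigl((p,y^a),\,v,\,(\xi^a,\eta^a)\bigr)\in\Lambda(U),\qquad
\eta^a_i\,\bigl(1-(y^a_i)^2\bigr)=0\quad(1\leq i\leq s),\\
\sum_a\lambda_a=1,\qquad \xi=\sum_a\lambda_a\xi^a.
\end{gather*}
Each step uses at most $w+1$ copies of the previous formula, so $\Lambda(V)$
is defined by an existential formula of size $S\,w^{O(k+1)}$. We check three
properties by induction.
\begin{itemize}
\item[(a)] The part of $\Lambda(V)$ above any compact set of points $p$ is
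compact. For fixed $(p,v)$, the set of corresponding $\xi$ is convex.
\item[(b)] Along any definable curve in $\Lambda(V)$, we have
$v'=\langle\xi,p'\rangle$ for all but finitely many values of the parameter.
\item[(c)] If $\xi\in\partial V(p)$, then $(p,V(p),\xi)\in\Lambda(V)$.
\end{itemize}
They are clear in depth zero. In (a), compactness follows from that for
$\Lambda(U)$, and convexity from Carath\'eodory's theorem.

For (b), choose $\lambda_a,y^a,\xi^a,\eta^a$ definably along the curve.
Outside finitely many values of the parameter, they are differentiable and
\begin{equation*}
v'=\langle\xi^a,p'\rangle+\langle\eta^a,(y^a)'\rangle\quad\text{for every }a.
\end{equation*}
Where $\eta^a_i\neq0$, the function $y^a_i$ takes an extreme value $\pm1$, so
its derivative vanishes. Hence the last term is zero, and averaging with the
weights $\lambda_a$ gives (b).

For (c), suppose first that $V$ is $C^1$ near $p$, and take $y\in I^s$ with
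$U(p,y)=V(p)$. The function $U-V$ has an extremum on $\R^n\times I^s$ at
$(p,y)$. So $\partial U(p,y)$ contains a vector $(\nabla V(p),\eta)$ such that
$\eta_i=0$ whenever $|y_i|<1$. By (c) for $U$, we get
$(p,V(p),\nabla V(p))\in\Lambda(V)$. Since $V$ is definable, it is $C^1$
outside a closed null set. The general case now follows from (a) and the
description of $\partial V$.

Let $\Gamma(V)$ be the projection of $\Lambda(V)$ on the coordinates $(p,v)$.
It contains the graph of $V$ by (c). An infinite fiber would contain an
interval, and definable choice would give a curve in $\Lambda(V)$ with $p$
constant and $v'=1$. This contradicts (b).
\end{proof}

We will cut the sets $\Gamma(V)$ at well-chosen levels.

\begin{lemma}\label{lem:levels}
Let $\Gamma\sub\R^2$ be defined by an existential formula of size $S$ with
real parameters, and suppose that it has finite fibers over the first
coordinate. There is an integer $B=2^{O(S^2)}$, independent of the parameters,
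such that $\{u\mid(u,c)\in\Gamma\}$ is infinite for at most $B$ values of $c$,
and has at most $B$ elements for every other $c$.
\end{lemma}

\begin{proof}
The second bound follows from Lemma~\ref{lem:flat}. Since $\dim\Gamma\leq1$,
the set $F$ of exceptional values of $c$ is finite. For $\delta>0$, let
\begin{equation*}
F_\delta=\{c\mid\exists u,\ (u,c)\in\Gamma\wedge(u+\delta,c)\in\Gamma\}.
\end{equation*}
An infinite definable subset of $\R$ contains an interval, so
$F\sub F_\delta$ for small $\delta$. The set
$\{(\delta,c)\mid c\in F_\delta\setminus F\}$ has finite fibers over $c$,
hence dimension at most $1$. Thus $F_\delta$ is finite for all but finitely
many $\delta$, and Lemma~\ref{lem:flat} bounds its cardinality.
\end{proof}

\section{Separation of scales}\label{sec:scales}

In this section, $\varphi_1,\ldots,\varphi_l$ is a Pfaffian chain on $\R^n$
and $A=\R[z_1,\ldots,z_n,\varphi_1,\ldots,\varphi_l]$. This is a Noetherian
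ring of analytic functions, closed under partial derivatives. We fix $h\in A$,
and let $Z\sub\R^N$ be the projection of $\{h=0\}$ on the first $N\geq1$
coordinates. {\em We assume that $Z$ has empty interior.}

Let $\HH$ be the Hardy field of germs at $\tau=+\infty$ of functions in $\SP$.

\subsection{Lifting a curve}

The next lemma is a form of fiber cutting, close to the desingularization
results of~\cite{w96,jw}.

\begin{lemma}\label{lem:lift}
Let $t\in\HH^N$ be the germ of a curve in $Z$. There is an $a\in\HH^n$, whose
first $N$ coordinates are $t$, such that the gradients $\nabla q(a)$ of the
functions $q\in A$ with $q(a)=0$ span a subspace of $\HH^n$ of codimension
less than $N$.
\end{lemma}

\begin{proof}
Let $a(\tau)$ be the point of the closed set
$\{h=0\}\cap(\{t(\tau)\}\times\R^{n-N})$ at which
\begin{equation*}
(w_0,w_1,\ldots,w_{n-N})=(z_{N+1}^2+\cdots+z_n^2,\ z_{N+1},\ldots,z_n)
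\end{equation*}
is lexicographically smallest. Let $\pp=\{q\in A\mid q(a)=0\}$, and let $e$ be
the codimension in question. Choose $q_1,\ldots,q_{n-e}\in\pp$ with
independent gradients at $a$. Cramer's rule gives vector fields
$D_1,\ldots,D_e$ with coefficients in $A$ that are independent at $a$ and
annihilate every $q_i$. For $q\in\pp$, the vector $\nabla q(a)$ is a
combination of the $\nabla q_i(a)$. Hence $D_j\pp\sub\pp$.

The ideal $\pp$ is finitely generated. So for all large $\tau$, every element
of $\pp$ vanishes at $a(\tau)$, and the equations $q_i=0$ define near
$a(\tau)$ a connected analytic manifold $Y_\tau$ with frame $D_1,\ldots,D_e$.
All iterated derivatives of $q\in\pp$ along this frame vanish at $a(\tau)$.
Therefore
\begin{equation}\label{eq:vanish}
\text{every }q\in\pp\text{ vanishes on }Y_\tau.
\end{equation}
In particular $h$ vanishes on $Y_\tau$, so $Y_\tau$ projects into $Z$. As $Z$
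has empty interior, it suffices to show that this projection is an immersion
at $a(\tau)$ for large $\tau$.

If it is not, some $A$-linear combination $D$ of the $D_j$ satisfies
$D(a)\neq0$ and $Dz_i\in\pp$ for $i\leq N$. Suppose that $Dw_j\in\pp$ for all
$j<k$. By~\eqref{eq:vanish}, the functions $h$, $z_1,\ldots,z_N$ and
$w_0,\ldots,w_{k-1}$ are constant on a short integral curve of $D$ through
$a(\tau)$. By the choice of $a(\tau)$, the restriction of $w_k$ to this curve
is minimal at $a(\tau)$. So $Dw_k$ vanishes at $a(\tau)$ for all large $\tau$,
that is, $Dw_k\in\pp$. By induction, $Dz_i\in\pp$ for all $i\leq n$, which
contradicts $D(a)\neq0$.
\end{proof}

\subsection{Points with separated coordinates}

For $r\in\N$ and $t_0\in\R$, consider the convex set
\begin{equation*}
C_r(t_0)=\{t\in\R^N\mid t_1\geq t_0,\
t_{j+1}\geq e_r(t_j)\text{ for }1\leq j<N\}.
\end{equation*}
For $N=2$, the following statement is essentially Rosenlicht's bound on the
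growth of germs in a Hardy field of finite rank~\cite{ro}, which also
underlies~\cite{g03,lms,vo}. We adapt his argument.

\begin{proposition}\label{prop:cone}
If $r\geq n+l$, then $Z\cap C_r(t_0)=\varnothing$ for large $t_0$.
\end{proposition}

\begin{proof}
Otherwise, there is a definable curve with $t(\tau)\in Z\cap C_r(\tau)$. Lift
it to $a$ by Lemma~\ref{lem:lift}. The field $K=\R(a,\varphi(a))\sub\HH$ has
transcendence degree at most $r$ over $\R$. The derivative of any element of
$K$ is a $K$-linear combination of $a_1',\ldots,a_n'$. These satisfy the
$K$-linear relations $\langle\nabla q(a),a'\rangle=0$ whenever $q(a)=0$. By
the lemma,
\begin{equation}\label{eq:dim}
\dim_K\operatorname{span}_K\{b'\mid b\in K\}<N.
\end{equation}

For germs $u,v$ tending to $+\infty$, write $u\ll v$ if $\log u/\log v\to0$.
Say that $u$ and $v$ are in the same {\em class} if this ratio has a finite
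positive limit. Germs in distinct classes are algebraically independent,
because one monomial dominates in any non-zero polynomial in them. So $K$
meets at most $r$ classes.

Let $\log_k$ be the $k$-th iterate of $\log$. For each $j$, the germs
$t_j,\log t_j,\ldots,\log_rt_j$ lie in $r+1$ distinct classes, and $t_j\in K$.
Let $k_j\in\{1,\ldots,r\}$ be the least integer such that the class of
$\log_{k_j}t_j$ misses $K$. Choose $g_j\in K$ in the class of
$\log_{k_j-1}t_j$, and put $u_j=\log g_j$. Then $u_j$ is in the class of
$\log_{k_j}t_j$, which misses $K$. Moreover $u_1\ll\cdots\ll u_N$, since
\begin{equation*}
\log_{k_j}t_j\leq\log t_j\ll t_j\leq\log_rt_{j+1}\leq\log_{k_{j+1}}t_{j+1}.
\end{equation*}

By~\eqref{eq:dim}, the germs $u_j'=g_j'/g_j$ satisfy a non-trivial relation
$\sum b_ju_j'=0$ with $b_j\in K$. Two of its non-zero terms must have the same
order of magnitude. So for some $i<j$, the ratio $u_j'/u_i'$ is asymptotic to
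an element of $K$. Now apply l'Hospital's rule to $u_j^{1/2}/u_i\to\infty$ and
to $u_j^{-1}/u_i^{-1}\to0$. We obtain
\begin{equation*}
u_j^{1/2}\leq u_j'/u_i'\leq u_j^2.
\end{equation*}
Thus $K$ meets the class of $u_j$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:cone}
Let $V(p,t)$, with $t\in\R^N$, be a min-max function of size $S$, depth $k$
and width $w$. One can compute an integer $r\leq S\,w^{O(k+1)}$ with the
following property. For every $p$, and all but finitely many $c\in\R$, there
is a $t_0$ such that $V(p,\cdot)$ omits the value $c$ on $C_r(t_0)$.
\end{corollary}

\begin{proof}
For fixed $p$, the set $\{(t,c)\mid(p,t,c)\in\Gamma(V)\}$ has dimension at
most $N$. So its section at the level $c$ has empty interior for all but
finitely many $c$. Apply Lemma~\ref{lem:flat} and Proposition~\ref{prop:cone}
to that section.
\end{proof}

\section{Approximation of definable sets}\label{sec:approx}

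\subsection{Replacing quantifiers by one limit}

We replace a condition on all large $s$ by a condition on one long interval of
values of $s$. The same device is known as metastability in quantitative
ergodic theory.

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Say that $V$ {\em represents} $\Phi$ if its term takes values in $[0,1]$ and
$V$ has the required limits. The inequality $h(x)>0$ is represented by the
term
\begin{equation*}
1-\exp\bigl(-\exp(t^2h(x)-t)\bigr).
\end{equation*}
If $V$ represents $\Phi$, then the min-max function $1-V$ represents
$\neg\Phi$. A product of terms represents a conjunction. Hence a
quantifier-free formula of size $L$ is represented by a term of size $O(L)$,
and it remains to treat an existential block.

Let $U(x,y,s)$ represent $\Phi(x,y)$, and define
\begin{equation*}
W(x,t,u)=\max_{y}\ \min_{\lambda\in I}\
U\Bigl(x,\ ty,\ \frac{u+t}2+\lambda\,\frac{u-t}2\Bigr),
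\end{equation*}
where each coordinate of $y$ ranges over $I$. This is a min-max function, and
for $0<t\leq u$,
\begin{equation*}
W(x,t,u)=\max_{\|y\|_\infty\leq t}\ \min_{t\leq s\leq u}U(x,y,s).
\end{equation*}
Let $r$ be given by Corollary~\ref{cor:cone} for $W$, with $N=2$. We claim
that $V(x,t)=W(x,t,e_r(t))$ represents $\exists y\,\Phi(x,y)$.

Suppose that $\Phi(x,y_0)$ holds for some $y_0$. For large $t$, we have
$V(x,t)\geq\inf_{s\geq t}U(x,y_0,s)$, which tends to $1$.

Suppose now that $\Phi(x,y)$ fails for all $y$, and fix $t>0$. As
$u\to\infty$, the continuous functions $y\mapsto\min_{t\leq s\leq u}U(x,y,s)$
decrease pointwise to $0$. By Dini's theorem, $W(x,t,u)\to0$. Take $c>0$
outside the finite exceptional set of Corollary~\ref{cor:cone}. For large $t$,
the function $W(x,t,\cdot)$ omits the value $c$ on $[e_r(t),\infty)$ and tends
to $0$, so $V(x,t)<c$. Since $c$ can be arbitrarily small, $V(x,t)\to0$.

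Each block adds $2$ to the depth and one new variable, so the width remains
$O(L)$. It adds $O(L+r)$ to the size, and so multiplies the size by at most
$L^{O(\nu)}$. After $\nu$ blocks, the size is $L^{O(\nu^2)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The condition $y\leq|h(p,t)|$ is given by a formula of size $O(L)$ with at
most $\nu+1$ blocks. Let $V(p,t,y,s)$ represent it, and apply
Corollary~\ref{cor:cone} to the three variables $(t,y,s)$. This gives
$r\leq L^{O(\nu^2)}$. For fixed $p$, there are $c\in(0,1)$ and $t_0$ such that
$V-c$ has constant sign on the connected set $C_r(t_0)$. Taking $y$ large, and
then $s$ large, shows that this sign is negative. Now take $t\geq t_0$ and
$y=e_r(t)$, and let $s\to\infty$. The limit of $V$ is not $1$, so
$|h(p,t)|<e_r(t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

The language of terms over $f$ is countable. Let $\MM$ be an
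$\aleph_1$-saturated elementary extension of $\R$ in this language. In this
subsection, formulas have no parameters unless these are displayed.

For a finite tuple $a$ in $\MM$, let $\dcl(a)$ be the countable set of values
at $a$ of definable functions. Let $\ecl(a)$ be the union of all {\em finite}
sets of the form $\{y\in\MM\mid\psi(a,y)\}$ with $\psi$ existential. A tuple
is {\em independent} if none of its coordinates lies in $\dcl$ of the others.

\begin{definition}
A tuple $a$ is {\em good} if every formula true of $a$ is implied, in $\R$, by
an existential formula true of $a$. A tuple $a=(t,b)$ is {\em dominated} if
$t>\N$ and every element of $\dcl(a)$ is less than $e_r(t)$ for some $r\in\N$.
\end{definition}

\begin{lemma}\label{lem:dense}
Let $a=(t,b)$ be dominated, and let $\alpha,\e\in\dcl(a)$ with $\e>0$. Then
$\ecl(a)$ meets the interval $(\alpha-\e,\alpha+\e)$.
\end{lemma}

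\begin{proof}
Write $\alpha=h(a)$ with $h$ definable, and let $V(p,y,s)$ represent the
formula $y>h(p)$. By transfer, the inequalities
\begin{equation*}
V(a,\alpha-\e,s)<1/3,\qquad V(a,\alpha+\e,s)>2/3
\end{equation*}
hold for all $s\in\MM$ beyond some threshold, which can be taken in $\dcl(a)$.
So they hold for $s=e_r(t)$ with a suitable $r\in\N$. By
Lemma~\ref{lem:levels} and transfer, there is a rational $c\in(1/3,2/3)$ such
that $\{y\mid(a,y,e_r(t),c)\in\Gamma(V)\}$ is finite. By the intermediate
value theorem, this set meets $(\alpha-\e,\alpha+\e)$.
\end{proof}

\begin{lemma}\label{lem:unique}
If $a$ is good, every element of $\ecl(a)$ is the only solution of some
existential formula $\theta(a,y)$.
\end{lemma}

\begin{proof}
Let the element be the $i$-th of the $k$ solutions of an existential formula
$\psi(a,y)$. Since $a$ is good, the formula ``$\psi(p,\cdot)$ has at most $k$
solutions'' is implied by an existential formula $\chi(p)$ true of $a$. Let
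$\theta(p,y)$ say that $\chi(p)$ holds and that there are solutions
$y_1<\cdots<y_k$ of $\psi(p,\cdot)$ with $y=y_i$.
\end{proof}

\begin{lemma}\label{lem:good}
Every independent dominated tuple is good.
\end{lemma}

\begin{proof}
We use induction on the length. A formula true of $t>\N$ is implied by an
inequality $t>n$, by o-minimality. This settles tuples of length one.

Let $(a,\beta)$ be independent and dominated, where $a$ begins with $t$ and
$\beta\in\MM$. Then $a$ is independent and dominated, hence good. Suppose that
$\Phi(a,\beta)$ holds. Since $\beta\notin\dcl(a)$, and $|\beta|$ is bounded by
an element of $\dcl(a)$, the formula $\Phi(a,\cdot)$ holds on an interval
$(\alpha_1,\alpha_2)$ that contains $\beta$ and has its endpoints in
$\dcl(a)$. Since $(a,\beta)$ is dominated, some $\e=1/e_r(t)$ satisfies
$\alpha_1+2\e<\beta<\alpha_2-2\e$. Lemma~\ref{lem:dense}, applied to
$\alpha_1+\e$ and $\alpha_2-\e$, gives $\gamma_1,\gamma_2\in\ecl(a)$ with
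\begin{equation*}
\alpha_1<\gamma_1<\beta<\gamma_2<\alpha_2.
\end{equation*}
Let $\theta_1,\theta_2$ define them as in Lemma~\ref{lem:unique}, and put
\begin{equation*}
\psi(p,u)=\exists y_1\exists y_2\
\bigl(\theta_1(p,y_1)\wedge\theta_2(p,y_2)\wedge y_1<u<y_2\bigr).
\end{equation*}
The formula $\forall u\,(\psi(p,u)\to\Phi(p,u))$ is true of $a$, so it is
implied by an existential formula $\chi(p)$ true of $a$. Then $\chi\wedge\psi$
is existential, is true of $(a,\beta)$, and implies $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $U\sub\R^n$ be open and definable, and let $x$ be a point of its extension
$U(\MM)$. Choose an open box with $x\in\prod_i(b_{2i-1},b_{2i})\sub U(\MM)$.
Intervals of $\MM$ are uncountable, so we can take each $b_j$ outside
$\dcl(b_1,\ldots,b_{j-1})$. By saturation, there is a $t>\dcl(b)$. The tuple
$(t,b)$ is independent, by the exchange property of $\dcl$.

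It is also dominated. Indeed, let $h$ be a definable function, and take $r$ as
in Corollary~\ref{cor:growth}. By transfer, $|h(b,s)|<e_r(s)$ for all $s$
beyond a threshold in $\dcl(b)$, and in particular for $s=t$.

By Lemma~\ref{lem:good}, the formula ``the box given by $b$ is contained in
$U$'' is implied by an existential formula $\chi$ true of $(t,b)$. The union
of the boxes given by all solutions of $\chi$ is a sub-Pfaffian subset of $U$
whose extension contains $x$. So $U(\MM)$ is covered by the extensions of the
sub-Pfaffian subsets of $U$. By saturation, finitely many of them suffice, and
$U$ is sub-Pfaffian.

Finally, a definable set is a finite union of cells. A cell $X$ is locally
closed, so it is the difference of the open definable sets
$\R^n\setminus(\overline X\setminus X)$ and $\R^n\setminus\overline X$.
\end{proof}

\section{Effective elimination}\label{sec:eff}

We certify that a list of witnesses is complete by the fact that no longer
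list exists. This is the census argument of complexity theory (see for
instance~\cite{he}).

\subsection{Sample trees}

Let $V(x,t)$ be given by Proposition~\ref{prop:limit} for the formula
$\Phi(x)$. Put $u_0=t$, and write the operators one coordinate at a time:
\begin{equation*}
V(x,u_0)=\opt_{u_1\in I}\cdots\opt_{u_n\in I}\ g(x,u_0,\ldots,u_n),
\qquad n=O(L).
\end{equation*}
Let $V_j(x,u_0,\ldots,u_j)$ be obtained by dropping the first $j$ operators,
so that $V_0=V$ and $V_n=g$. When the remaining coordinates are grouped into
their original blocks, $V_j$ is a min-max function of depth at most $2\nu$.
Hence $\Gamma(V_j)$ is defined by a formula of size $L^{O(\nu^2)}$.

Fix $x$. For a sequence $\sigma=(u_0,\ldots,u_{j-1})$ of length
$0\leq j\leq n$ and a real number $c$, let
\begin{equation*}
Z(\sigma,c)=\{u\mid(x,\sigma,u,c)\in\Gamma(V_j)\},
\end{equation*}
where $u$ ranges over $\R$ if $j=0$, and over $I$ otherwise. By
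Lemma~\ref{lem:levels}, there is a $B=2^{L^{O(\nu^2)}}$, independent of $x$
and $\sigma$, such that $Z(\sigma,c)$ is infinite for at most $B$ values of
$c$ and otherwise has at most $B$ elements. Put
\begin{equation*}
\e=\frac1{3(n+1)},\qquad Q=\frac{B+2}{\e},\qquad
G=\Bigl\{\frac1Q,\frac2Q,\ldots,\frac{Q-1}Q\Bigr\}.
\end{equation*}
An open subinterval of $[0,1]$ of length at least $\e$ contains more than $B$
points of $G$. So for each $\sigma$, it contains a $c\in G$ for which
$Z(\sigma,c)$ is finite.

\begin{definition}
A {\em sample tree} for $x$ is a non-empty set $\TT$ of real sequences of
length at most $n+1$, closed under taking initial segments, with the following
property. For each $\sigma\in\TT$ of length at most $n$, the set
$\{u\mid(\sigma,u)\in\TT\}$ of its {\em successors} is contained in
$\{1\}\cup\bigcup_{c\in G}Z_c$, for some sets $Z_c\sub Z(\sigma,c)$ with at
most $B$ elements each.
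\end{definition}

A sample tree has at most $M=(2+QB)^{n+1}=2^{L^{O(\nu^2)}}$ elements. If all
its elements of length at most $n$ have a successor, we assign {\em scores} as
follows. A sequence $\sigma$ of length $n+1$ has score $g(x,\sigma)$. If
$\sigma$ has length $1\leq j\leq n$, its score is the minimum or the maximum,
according to the $j$-th operator, of the scores of the sequences
$(\sigma,u)\in\TT$. The score of $\TT$ is the score of $(u_0)$, where $u_0$ is
the largest successor of the empty sequence.

\begin{lemma}\label{lem:tree}
Let $\TT$ be a sample tree for $x$ of the largest possible cardinality. Then
its score is defined, and exceeds $1/2$ if and only if $\Phi(x)$ holds.
\end{lemma}

\begin{proof}
Let $\sigma\in\TT$ have length $j\leq n$. Its successors include $1$ and all
the points of each finite set $Z(\sigma,c)$ with $c\in G$, since otherwise
$\TT$ could be enlarged. In particular, the scores are defined.

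Let $j\geq1$, and suppose that the $j$-th operator is a maximum; the other
case is symmetric. Let $v$ be the largest value of $V_j(x,\sigma,\cdot)$ on
the successors of $\sigma$. Then $v\leq V_{j-1}(x,\sigma)$. If the difference
were at least $\e$, some $c\in G$ with $Z(\sigma,c)$ finite would lie strictly
between these two numbers. By continuity, $V_j(x,\sigma,u)=c$ for some
$u\in I$. This $u$ lies in $Z(\sigma,c)$, so it is a successor, which
contradicts $c>v$. By descending induction on $j$, the score of $\sigma$ is
within $(n+1-j)\e$ of $V_{j-1}(x,\sigma)$.

Now let $u_0$ be the largest successor of the empty sequence. If $V(x,u_0)$
differed by at least $\e$ from $\lim_{t\to\infty}V(x,t)$, the same argument
would give a successor larger than $u_0$. Hence the score of $\TT$ is within
$(n+1)\e=1/3$ of this limit, which is $1$ if $\Phi(x)$ holds and $0$
otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{th:eff} and Corollary~\ref{cor:dec}}

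Let $\Psi_N(x)$ say that there is a sample tree for $x$ with at least $N$
elements. Let $\Theta_N(x)$ say that there is one whose score is moreover
defined and greater than $1/2$. If $N^*$ is the largest cardinality of a
sample tree for $x$, only the disjunct $N=N^*$ of~\eqref{eq:normal} can hold.
By Lemma~\ref{lem:tree}, it holds exactly when $\Phi(x)$ does.

To write these formulas, take the abstract rooted tree of height $n+1$ in
which every inner node has one child reserved for the value $1$, and $B$
children for each $c\in G$. It has at most $M$ nodes. To each node, attach a
variable in $\{0,1\}$ telling whether it is occupied, a variable for its
value, and a variable for its score. We require that the root and the parents
of occupied nodes be occupied, and that occupied siblings have distinct
values. We also require that the value of an occupied child be $1$, or belong
to the relevant set $Z(\sigma,c)$, according to its position. Membership in
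$Z(\sigma,c)$ is an existential condition, and it occurs only positively. The
count of occupied nodes and the rules for the scores are quantifier-free. So
$\Psi_N$ and $\Theta_N$ are existential, and they can be written in time
polynomial in $M$. This proves Theorem~\ref{th:eff}.

For a sentence $\Phi$, binary search on the sentences $\Psi_N$ finds $N^*$
with $O(\log M)$ calls to the oracle, and one more call decides
$\Theta_{N^*}$.

Finally, let $X$ be a definable set. By the triangulation theorem, there is a
union $X'$ of open faces of a standard simplex, and a formula $\theta$, such
that the sentence ``for some values of its parameters, $\theta$ defines a
homeomorphism from $X$ onto $X'$'' is true. We can enumerate the pairs
$(X',\theta)$ and test these sentences until we find a true one. The homology
of the semilinear set $X'$ is then computed without the oracle. \hfill$\Box$

\section{A Hausdorff limit that is not sub-Pfaffian}\label{sec:ex}

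We use the error function and Owen's function, normalized as
\begin{equation*}
E(u)=\int_0^ue^{-s^2}\,ds,\qquad
T(h,a)=\int_0^a\frac{e^{-h^2(1+s^2)}}{1+s^2}\,ds.
\end{equation*}
We have $\partial T/\partial h=-2e^{-h^2}E(ah)$. With $a=1/(2+e^y)$, the
functions
\begin{equation*}
e^y,\quad a,\quad \frac1{1+a^2},\quad e^{-h^2},\quad e^{-a^2h^2},\quad
E(ah),\quad T(h,a)
\end{equation*}
form a Pfaffian chain $f=(f_1,\ldots,f_7)$ in the variables $(h,y)\in\R^2$.
Note that $0<a<1/2$. As $y\to-\infty$, the curves
$\{(h,v)\mid0\leq h\leq1,\ v=f_7(h,y)\}$ have the Hausdorff limit
\begin{equation*}
X_0=\{(h,T(h,1/2))\mid0\leq h\leq1\}.
\end{equation*}
We prove that $X_0$ is not sub-Pfaffian over $f$. The method is that of
Ax~\cite{ax}, whose theorem was applied to questions of definability by
Bianconi~\cite{bi}.

\subsection{Differential forms}

Let $\Omega$ be the $\HH$-vector space of K\"ahler differentials of $\HH$ over
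$\R$. Its linear functionals are the derivations of $\HH$ over $\R$. For
$v,u,h,a\in\HH$, put
\begin{align*}
\omega(v)&=e^{-v}\,d(e^v)-dv,\\
\mu(u)&=d(E(u))-e^{-u^2}du,\\
\theta(h,a)&=d(T(h,a))+2e^{-h^2}E(ah)\,dh
-\frac{e^{-h^2(1+a^2)}}{1+a^2}\,da+2E(h)\,\mu(ah).
\end{align*}
The forms $\omega(v)$ are closed, and $\omega$ is a $\Q$-linear map on
$\HH/\R$. We use the following fact from~\cite[proof of Theorem~3]{ax}:
{\em if $v_1,\ldots,v_k$ are $\Q$-linearly independent modulo $\R$, then
$\omega(v_1),\ldots,\omega(v_k)$ are linearly independent over $\HH$.}

Let $\Omega_0$ be the span of the forms $\omega(v)$, and let
$\overline\Omega=\Omega/\Omega_0$. The exterior derivative induces a map
$\overline\Omega\to\bigwedge^2\overline\Omega$, and modulo $\Omega_0$
exponentials are differentiated by the usual rule. Thus $d\mu(u)=0$ in
$\bigwedge^2\overline\Omega$. The exterior derivative of the first three terms
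of $\theta(h,a)$ is $-2e^{-h^2}dh\wedge\mu(ah)$, and therefore
\begin{equation}\label{eq:dtheta}
d\theta(h,a)=2\,\mu(h)\wedge\mu(ah)\quad
\text{in }{\textstyle\bigwedge^2}\overline\Omega.
\end{equation}

Let $\iota$ be contraction with the derivation $d/d\tau$ of $\HH$, and let
$\LL=d\iota+\iota d$. We have $\LL(b\alpha)=b'\alpha+b\,\LL\alpha$. All the
forms $\omega,\mu,\theta$ are killed by $\iota$. Hence $\LL$ kills the forms
$\omega$ and acts on $\overline\Omega$, where it kills the forms $\mu$ and
$\theta$. The following principle holds in both $\Omega$ and
$\overline\Omega$.
\begin{itemize}
\item[$(*)$] If $\alpha=\sum b_i\alpha_i$, where the $\alpha_i$ are linearly
independent and $\LL$ kills $\alpha$ and every $\alpha_i$, then $b_i'=0$, so
that $b_i\in\R$.
\end{itemize}

\begin{lemma}\label{lem:erf}
The forms $\mu(u)$, for positive non-constant $u\in\HH$, are linearly
independent in $\overline\Omega$.
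\end{lemma}

\begin{proof}
Otherwise, take a shortest relation $\sum c_j\mu(u_j)\in\Omega_0$. By $(*)$,
we may assume that the $c_j$ are non-zero real numbers. The form
$\tilde\mu(u)=\mu(u)+E(u)\,\omega(u^2)$ satisfies
$d\tilde\mu(u)=\mu(u)\wedge\omega(u^2)$ in $\bigwedge^2\Omega$, so $\LL$ kills
it in $\Omega$. By $(*)$, the element $\sum c_j\tilde\mu(u_j)$ of $\Omega_0$
is a real combination of forms $\omega(v)$. It is therefore closed:
\begin{equation}\label{eq:wedge}
\sum_jc_j\,\mu(u_j)\wedge\omega(u_j^2)=0.
\end{equation}

Suppose that $u_j^2-u_1^2\notin\R$ for some $j$. Choose a $\Q$-linear map
$\lambda:\HH/\R\to\Q$ with $\lambda(u_j^2)\neq\lambda(u_1^2)$. By Ax's result,
some linear functional on $\Omega$ sends every $\omega(v)$ to $\lambda(v)$.
Contracting~\eqref{eq:wedge} with it gives
$\sum c_j\lambda(u_j^2)\mu(u_j)\in\Omega_0$. Subtracting $\lambda(u_1^2)$
times the original relation, we get a shorter non-trivial one, which is
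impossible.

So $u_j^2=w+\gamma_j$ for a non-constant germ $w$ and distinct real numbers
$\gamma_j$. By~\eqref{eq:wedge}, $\sum c_j\mu(u_j)$ is a multiple of
$\omega(w)$. The differential of $\sum c_jE(u_j)$ is then a combination of
$dw$ and $d(e^w)$, so this germ is algebraic over $\R(w,e^w)$. The algebraic
relation holds on an interval of values of $w$. Hence the analytic function
$\sum c_jE(\sqrt{w+\gamma_j})$ of the complex variable $w$ is algebraic over
$\C(w,e^w)$. So is its continuation around $-\gamma_1$, which changes the sign
of the first term only. Taking the difference, we find that $E(u)$ is
algebraic over $\C(u,e^{u^2})$. This contradicts Liouville's theorem that $E$
is not elementary.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sharp}}

Suppose that $X_0$ is sub-Pfaffian over $f$, with real parameters. Write it as
a projection as in Lemma~\ref{lem:flat}, with a chain $\varphi$ on $\R^n$. Let
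$x=1/\tau\in\HH$. Since $X_0$ has empty interior, Lemma~\ref{lem:lift} lifts
the germ $(x,T(x,1/2))$ to a germ $z\in\HH^n$.

Let $\delta$ be a derivation of $\HH$ over $\R$ that annihilates the following
forms: all $\omega(v)$, all $\mu(u)$, and all $\theta(h,a)$ with $0<a<1/2$.
Then $\delta$ obeys the chain rule for $\exp$ and for $f_1,\ldots,f_7$, at all
arguments in $\HH$. So $\langle\nabla q(z),\delta z\rangle=0$ for every
polynomial $q$ in the coordinates and $\varphi$ such that $q(z)=0$. By
Lemma~\ref{lem:lift}, these linear equations have a space of solutions of
dimension at most one. It contains $z'\neq0$, so $\delta z$ is a multiple of
$z'$. Looking at the first two coordinates, we obtain
\begin{equation*}
\delta\bigl(T(x,1/2)\bigr)=-2e^{-x^2}E(x/2)\,\delta x,
\end{equation*}
and so $\delta$ annihilates $\theta(x,1/2)$.

By duality, $\theta(x,1/2)$ is in the span of the forms listed above. By
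$(*)$, we have in $\overline\Omega$ a relation
\begin{equation*}
\theta(x,1/2)=\sum_ic_i\,\theta(h_i,a_i)+\sum_jb_j\,\mu(u_j),
\end{equation*}
with real coefficients and with $0<a_i<1/2$. Applying $d$ and
using~\eqref{eq:dtheta} gives
\begin{equation*}
\mu(x)\wedge\mu(x/2)=\sum_ic_i\,\mu(h_i)\wedge\mu(a_ih_i).
\end{equation*}
We have $\mu(-u)=-\mu(u)$, and $\mu$ vanishes on constants. By
Lemma~\ref{lem:erf}, there must be an $i$ such that
$\{|h_i|,\,a_i|h_i|\}=\{x,\,x/2\}$. Then $a_i$ equals $1/2$ or $2$, a
contradiction. \hfill$\Box$

\end{document}
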